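\documentclass[11pt,a4paper]{amsart}
\usepackage[centering]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\uz}{\underline{\zeta}}
\newcommand{\sy}{\mathsf{y}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Asymptotic stability with a point vortex]{On the asymptotic stability of solitary water waves with a point vortex}
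\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study two-dimensional capillary-gravity waves on deep water with a submerged point vortex. Varholm, Wahl\'en, and Walsh showed that the small solitary waves of this system are orbitally stable as long as the solution obeys an a priori bound in a high Sobolev norm. We prove that these waves are asymptotically stable, and we assume no such bound. Any perturbation of small energy radiates away from the vortex at a linear rate. If the solution is global, then the depth of the vortex converges and the flow around it relaxes to a solitary wave. The admissible size of the perturbation does not depend on the vortex strength, which may be arbitrarily large if the vortex is deep enough.

The main ingredient is a local energy decay estimate for the full free boundary Euler equations that requires only smallness of the energy. In particular, the surface may be arbitrarily steep. The estimate also applies to irrotational waves.
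\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A vortex submerged in water deforms the surface above it, and is in turn carried about by the waves on that surface. The two effects can balance, so that the vortex and a localized deformation travel together at constant speed. It is natural to ask whether the motion actually tends toward such states. If one of them is disturbed, does the disturbance radiate away and leave a steady wave behind? In this paper we show that it does, for slowly moving capillary-gravity waves on deep water.

Let the fluid occupy the region $\Omega_t=\{y<\eta(t,x)\}$, with free surface $S_t$ and normal vector $N=(-\eta_x,1)$. Its velocity $v$ is irrotational except for a point vortex of strength $\epsilon$ at $(\bar x(t),-a(t))$, so that $v=\nabla\Phi$ near $S_t$. The equations of motion are
\begin{equation}\label{euler}
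\left\{
\begin{aligned}
&\nabla\cdot v=0,\qquad \nabla^\perp\cdot v=\epsilon\,\delta_{(\bar x,-a)} &&\text{in }\Omega_t,\\
&\eta_t=v\cdot N &&\text{on }S_t,\\
&\Phi_t+\tfrac12|v|^2+g\eta-b\,\partial_x\big(\eta_x/\jb{\eta_x}\big)=0 &&\text{on }S_t,\\
&(\dot{\bar x},-\dot a)=\Big(v-\frac{\epsilon}{2\pi}\nabla^\perp\log|\cdot-(\bar x,-a)|\Big)\Big|_{(\bar x,-a)}.
\end{aligned}
\right.
\end{equation}
Here $g>0$ is the gravitational constant, $b>0$ is the surface tension, $\nabla^\perp=(-\partial_y,\partial_x)$, and $\jb{p}=\sqrt{1+p^2}$. The last equation is the Helmholtz--Kirchhoff law.

Solitary waves for \eqref{euler} were constructed by Shatah, Walsh, and Zeng \cite{SWZ}; see \cite{Varholm,CVWW} for finite depth. For fixed small $\epsilon$ they form a family parameterized by the depth $a$, with speed $c\approx-\epsilon/(4\pi a)$. Varholm, Wahl\'en, and Walsh \cite{VWW} extended the theory of Grillakis, Shatah, and Strauss \cite{GSS} to prove that these waves are \emph{conditionally orbitally} stable: a solution that starts close to one of them in the energy norm stays close to its translates, for as long as it obeys a given bound in a much stronger norm. Results of the same type hold for irrotational waves \cite{Mielke,Buffoni,GW}. The instability of waves carrying a dipole was shown by Le \cite{Le}, and the existence and orbital stability of wave-borne vortices are studied further in the recent paper \cite{SWZh}.

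Orbital stability says nothing about the eventual fate of the perturbation. Asymptotic stability is known for model equations such as KdV \cite{PW,MM}, and Pego and Sun \cite{PS} proved it at the linear level for small irrotational gravity waves. Long-time and global solutions with point vortices have been obtained for gravity waves when a vortex pair retreats from the surface, so that the interaction fades \cite{Su,SSW}. To our knowledge, there has been no asymptotic stability result for a wave that carries a vortex along with it. Informally, we prove the following.

\begin{theorem}[Main result]\label{informal}
Solitary capillary-gravity waves with a point vortex are asymptotically stable when their speed is sufficiently small. More precisely, suppose that a solution on $[0,T)$ starts from such a wave plus a perturbation of small energy $\delta^2$. Then for all $R\ge1$,
\[
\int_0^T\big(\text{energy of the perturbation within distance $R$ of the vortex}\big)\,dt\le CR\delta^2,
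\]
with $C$ independent of $T$. If $T=\infty$, then the depth of the vortex has a limit, and the solution converges locally, in the frame of the vortex, to the solitary wave with that depth.
\end{theorem}

The precise version is Theorem~\ref{main}. No bound is assumed on any higher norm of the solution, or even on the slope of the surface. The estimate says that the perturbation spends a time $O(R)$ within distance $R$ of the vortex, which is what a linear wave packet would do. The threshold for $\delta$ is independent of $\epsilon$. Hence the theorem describes \emph{all} motions of small energy in the presence of a weak vortex, and not only those in a neighborhood that shrinks with the wave.

We do not prove that solutions exist globally, and the theorem applies only while the surface is a graph and the solution retains its qualitative regularity. Also, without an a priori bound, a very short wave could carry a fixed amount of energy past the vortex in a very short time. The local convergence in the energy norm is therefore obtained after averaging over unit time intervals. Under the a priori bound of \cite{VWW}, no averaging is needed.

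Our approach is to differentiate a weighted momentum, as in the virial method for solitons \cite{MM,KMM}. For water waves, such multipliers go back to the conservation laws of Benjamin and Olver \cite{BO}, and were used in control theory by Alazard \cite{Alazard}. The closest earlier work is that of Alazard, Ifrim, and Tataru \cite{AIT1,AIT2}. They proved local energy decay for irrotational gravity waves, and for capillary-gravity waves at low Bond number, by combining different momentum densities. Their estimates are uniform in the depth and the surface tension, which ours are not. On the other hand, they assume that the solution stays small in a scale-invariant norm that controls the slope. This hypothesis is not supplied by the conservation laws.

There are two obstacles to working with the energy alone. Both come from the kinetic part of the momentum flux, which is the indefinite quantity $v_1^2-v_2^2$. The first concerns long waves. We take the derivative of the weight to be a Poisson kernel, so that the contribution of the bulk of the fluid collapses to an integral along a single vertical ray. An equipartition identity on that ray shows that the bad part of this integral costs only half of what gravity provides. The second obstacle concerns short waves, which can be steep even when the energy is small. They make a contribution of full size in a thin layer at the surface. We absorb it using a high-frequency version of the virial identity of Alazard and Zuily \cite{AZ}, together with the convexity of arc length. Finally, all of this is done relative to a solitary wave that follows the vortex, in such a way that the coupling terms only involve quantities controlled by the energy.

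\subsection*{Plan of the article}
Section~\ref{setting} contains the precise statements. In Section~\ref{relative}, we derive the equations for the perturbation and prove a trace estimate that is insensitive to the slope. The local energy decay estimate is proved in Section~\ref{decay}, and the main results are deduced from it in Section~\ref{stability}. The solitary waves are constructed in Appendix~\ref{existence}.

\section{Setting and main results}\label{setting}

\subsection{Formulation and hypotheses}
We use the solution class of \cite{VWW}. Let $\Theta$ be the potential of a unit vortex at $(\bar x,-a)$ together with an opposite one at $(\bar x,a)$. Then $v-\epsilon\nabla\Theta$ is the gradient of a harmonic function in $\Omega_t$, whose trace on $S_t$ we call $\phi$. By a \emph{solution} on $[0,T)$ we mean a solution of \eqref{euler} with $(\bar x,a)\in C^1$, $|\eta(t,\bar x)|<a$, and
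\begin{equation}\label{class}
(\eta,\phi)\in C^0\big([0,T);H^{\sigma+1/2}(\R)\times(\dot H^\sigma(\R)\cap\dot H^{1/2}(\R))\big)\quad\text{for some }\sigma>\tfrac52.
\end{equation}
It follows from the equations that $\eta_t$ and $\phi_t$ are continuous with values in $H^1(\R)$. This regularity serves only to justify differentiations and integrations by parts. Solutions conserve the momentum
\begin{equation}\label{momentum}
P=-\epsilon a+\int_\R\eta\,\partial_x(\Phi|_{S_t})\,dx;
\end{equation}
see \cite[Section 5.2]{VWW}.

Fix a lower bound $a_*>0$ for the initial depth $a_0$ of the vortex. Changing the unit of length alters $g$ and $b$ but not the form of \eqref{euler}, so we may and do take $a_*=32$. All implicit constants depend only on $g$ and $b$. We write $z=x+iy$ and
\[
\mu=\frac{|\epsilon|}{a_0},\qquad \varpi(z)=\frac{a_0}{a_0^2+|z|^2}.
\]
Thus $\mu$ is comparable to the wave speed. When no argument is shown, $\varpi$ means $\varpi(x)$.

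\begin{proposition}[Solitary waves]\label{waves}
If $a_0\ge a_*$ and $\mu$ is sufficiently small, then there is a $C^1$ family of symmetric solitary waves with vortex at $(0,-a)$, for $a\in[a_0/2,2a_0]$. Their speed is $c(a)=-\frac{\epsilon}{4\pi a}(1+O(\mu^2))$, and their profile $\eta^a$ satisfies
\[
|\partial_x^j\eta^a|+a_0|\partial_a\partial_x^j\eta^a|\lesssim\mu^2a_0^{1-j}\varpi(x),\qquad 0\le j\le3.
\]
The velocity $U^a=\nabla\Phi^a$ extends to $\{y<a_0/16\}$ as an incompressible field that is irrotational away from the vortex. On the part of this region where $|z+ia|\ge a_0/8$, and for $0\le j\le 3$,
\[
|\nabla^jU^a|+a_0|\nabla^j\partial_aU^a|\lesssim\mu a_0^{1-j}\varpi(z),\qquad|\partial_a\Phi^a|\lesssim\mu\,(a_0\varpi(z))^{1/2}.
\]
\end{proposition}

The proof is in Appendix~\ref{existence}. For fixed $a_0$ and small $\epsilon$, these are the waves studied in \cite{SWZ,VWW}.

We compare a solution to the solitary wave that has its vortex at the same place. From now on, $x$ is measured from $\bar x(t)$. Set
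\[
\zeta=\eta-\eta^{a(t)},\qquad\nabla\varphi=v-U^{a(t)}.
\]
The singularities cancel, so $\varphi$ is harmonic in all of $\Omega_t$. The \emph{energy of the perturbation} is
\begin{equation}\label{energy}
\E(t)=\frac12\iint_{\Omega_t}|\nabla\varphi|^2+\int_\R\Big(\frac g2\zeta^2+bH\Big)dx,
\end{equation}
where $H$ is the relative arc length
\[
H=H(p,q)=\jb{p+q}-\jb p-\frac{pq}{\jb p},\qquad p=\eta^a_x,\quad q=\zeta_x.
\]
For $|p|\le1$ we have $H\approx\min(q^2,|q|)$. Consequently $\|\zeta\|_{L^\infty}\lesssim\E^{1/2}$ when $\E\le1$. This bound uses only the second integral in \eqref{energy}, and when that integral is small it ensures that $U^a$ is defined throughout $\Omega_t$. Let $\E_R(t)$ denote \eqref{energy} with the integrals restricted to $|x|<R$ and $y>-R$.

\subsection{Main results on asymptotic stability}

\begin{theorem}[Asymptotic stability]\label{main}
There exist $\mu_*,\delta_*,C>0$ such that the following holds whenever $a_0\ge a_*$ and $0<|\epsilon|\le\mu_*a_0$. Consider a solution on $[0,T)$, where $0<T\le\infty$, with $a(0)=a_0$ and $\delta\coloneqq\E(0)^{1/2}\le\delta_*$.
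\begin{enumerate}[label=\rm(\alph*)]
\item For all $t\in[0,T)$,
\[
\tfrac12\delta^2\le\E(t)\le2\delta^2,\qquad|a(t)-a_0|\le C\delta a_0^{-1/2}.
\]
\item For all $R\ge1$,
\[
\int_0^T\E_R(t)\,dt\le CR\delta^2,\qquad\int_0^T\big(|\dot{\bar x}-c(a)|^2+|\dot a|^2\big)\,dt\le\frac{C\delta^2}{a_0}.
\]
\item If $T=\infty$, then there is a depth $a_\infty$ such that, as $t\to\infty$,
\[
a(t)\to a_\infty,\qquad\frac{\bar x(t)}t\to c(a_\infty),\qquad\eta(t)\to\eta^{a_\infty}\text{ in }L^2_{\mathrm{loc}},
\]
and $\int_t^{t+1}\E_R\,dt'\to0$ for every $R$.
\item If $T=\infty$ and $(\eta,\phi)$ is bounded in the space in \eqref{class}, then moreover $\E_R(t)\to0$ for every $R$, and $(\dot{\bar x},\dot a)\to(c(a_\infty),0)$.
\end{enumerate}
\end{theorem}

The lower bound in (a) shows that the convergence can only be local. Together with (b), it also gives a rigidity statement.

\begin{corollary}[Rigidity]\label{rigidity}
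In the setting of Theorem~\ref{main}, suppose that $T=\infty$ and that the perturbation stays localized, in the sense that $\sup_t(\E(t)-\E_R(t))\to0$ as $R\to\infty$. Then the solution is the solitary wave of depth $a_0$. In particular, there are no other solutions with $\delta\le\delta_*$ that are steady or time-periodic in the frame of the vortex.
\end{corollary}

The same method applies without a vortex. In that case we take $\eta^a=0$ and $U^a=0$, so that $\E$ is the usual conserved energy, and $\bar x(t)$ is the position of an arbitrary observer.

\begin{theorem}[Irrotational waves]\label{irrotational}
Let $\epsilon=0$. There exist $\mu_*,\delta_*,C>0$ such that every solution with $\E\le\delta_*^2$ satisfies $\int_0^T\E_R\,dt\le CR\,\E$ for all $R\ge1$ and every $C^1$ function $\bar x$ with $|\dot{\bar x}|\le\mu_*$.
\end{theorem}

\begin{remark}
Some restriction on the speed of the observer is necessary, because there are irrotational solitary waves of arbitrarily small energy \cite{IK,GW}. They travel at nearly the minimum phase speed. For the same reason, one should not expect the outgoing part of the solution in Theorem~\ref{main} to be purely dispersive.
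\end{remark}

\section{The equations relative to the solitary wave}\label{relative}

In this section and the next, we consider a solution on a compact interval $[0,T]$ and assume that
\begin{equation}\label{standing}
\frac{a_0}2\le a(t)\le2a_0,\qquad\mu+\E(t)^{1/2}+2\|\eta(t)\|_{L^\infty}+\|\zeta(t)\|_{L^\infty}\le\lambda,
\end{equation}
where $\lambda\le1/100$ is a small parameter. The fluid is then the union of the half-plane $\{y\le-\lambda\}$ and the thin layer
\[
L=\{-\lambda<y<\eta\}.
\]
Single integrals are over $x\in\R$ and double integrals are over $\Omega_t$, unless indicated otherwise.

\subsection{Nonlocal formulation}
Let $\psi=\varphi|_{S_t}$, and define on $S_t$
\[
G\psi=\nabla\varphi\cdot N,\qquad\cN=\varphi_y\,G\psi-\tfrac12|\nabla\varphi|^2.
\]
Write $\beta=\nabla\varphi(0,-a)$. The regular part of $U^a$ at the vortex is $(c,0)$, and hence
\begin{equation}\label{vortex}
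\dot{\bar x}=c(a)+\beta_1,\qquad\dot a=-\beta_2.
\end{equation}
We abbreviate $U=U^{a(t)}$ and introduce
\begin{gather*}
V=U-(c+\beta_1,0),\qquad B=cU_1-\tfrac12|U|^2,\\
r=\beta_1\eta^a_x+\beta_2\partial_a\eta^a,\qquad\Sigma=\beta_1U_1+\beta_2\partial_a\Phi^a,\\
\Gamma(x,\tau)=\int_0^\tau V_1(x,\eta^a+\tau')\,d\tau',\qquad\cR(x,\tau)=B(x,\eta^a+\tau)-B(x,\eta^a).
\end{gather*}
Subscripts on $\Gamma$ and $H$ denote partial derivatives, while $\partial_x[\,\cdot\,]$ is the total derivative after substituting $\tau=\zeta(x)$.

\begin{lemma}\label{equations}
In the frame of the vortex, $\eta_t=G\psi+V\cdot N$ and
\begin{align}
\zeta_t&=G\psi-\partial_x[\Gamma(x,\zeta)]+r,\label{zeta}\\
\psi_t&=-g\zeta+b\,\partial_x[H_q]+\cN-\Gamma_\tau(x,\zeta)\psi_x+\cR(x,\zeta)+\Sigma(x,\eta).\label{psi}
\end{align}
\end{lemma}

\begin{proof}
The first identity is the kinematic condition. The field $V$ is divergence free, and $V\cdot(-\eta^a_x,1)=\beta_1\eta^a_x$ on $y=\eta^a$. Therefore $\partial_x[\Gamma(x,\zeta)]=-V\cdot N+\beta_1\eta^a_x$. As $\partial_t\eta^a=-\beta_2\partial_a\eta^a$, this gives \eqref{zeta}.

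Inserting $\Phi=\Phi^a+\varphi$ in Bernoulli's law, we obtain
\[
\varphi_t+V\cdot\nabla\varphi+\tfrac12|\nabla\varphi|^2=B+\Sigma-g\eta+b\,\partial_x(\eta_x/\jb{\eta_x})\quad\text{on }S_t.
\]
For the solitary wave itself, $B(x,\eta^a)-g\eta^a+b\,\partial_x(\eta^a_x/\jb{\eta^a_x})=0$. Subtract this, and use $\psi_t=\varphi_t+\varphi_y\eta_t$ and $V\cdot\nabla\varphi-\varphi_yV\cdot N=V_1\psi_x$, to get \eqref{psi}.
\end{proof}

By the mean value property, $|\beta|\lesssim\lambda$. For $|\tau|\le1$, Proposition~\ref{waves} thus yields
\begin{equation}\label{coefficients}
\begin{gathered}
|\Gamma_\tau|\lesssim\lambda,\qquad|\nabla\Gamma_\tau|+|\nabla^2\Gamma_\tau|\lesssim\mu\varpi,\qquad|\cR_\tau|+|\nabla\cR_\tau|\lesssim\mu^2\varpi,\\
|r|+|r_x|\lesssim\mu^2|\beta|\varpi,\qquad|\Sigma|\lesssim\mu|\beta|(a_0\varpi(z))^{1/2},\qquad|\nabla\Sigma|\lesssim\mu|\beta|\varpi(z),
\end{gathered}
\end{equation}
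where the bounds on $\Sigma$ hold for $|z+ia|\ge a_0/8$. Note also that $\Gamma(x,0)=\cR(x,0)=0$.

We will need the following properties of $H$, valid for $|p|\le1$:
\begin{equation}\label{H}
\begin{gathered}
H\le qH_q\lesssim H,\qquad|H_q|\le2,\qquad|q-H_q|\lesssim H+p^2|H_q|,\\
H_q^2+|H_p|+(1+|q|)|qH_q-H|\lesssim H.
\end{gathered}
\end{equation}
The very first inequality is convexity in $q$. The others follow from Taylor's theorem when $|q|\le1$. When $|q|>1$, they follow from $H\approx|q|$ and the boundedness of $qH_q-H=\jb p-(1+p^2+pq)/\jb{p+q}$. Lastly, the chain rule gives
\begin{equation}\label{chain}
q\,\partial_x[H_q]=\partial_x[qH_q-H]+H_p\,\eta^a_{xx}.
\end{equation}

\subsection{Local energies and boundary integrals}
For $R\ge1$, let
\[
w_R(x)=\frac R{x^2+R^2}.
\]
This weight has integral $\pi$, satisfies $|\partial_x^jw_R|\lesssim R^{-j}w_R$, and changes by a bounded factor over distances $O(R)$. Observe that $\varpi=w_{a_0}$. Define
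\[
K_R=\iint_{y>-4R}w_R|\nabla\varphi|^2,\qquad\Pi_R=\int w_R(\zeta^2+H),\qquad e_R=K_R+\Pi_R.
\]
Directly from the definitions,
\begin{equation}\label{compare}
\frac{\E_R}R\lesssim e_R\lesssim\sum_{j\ge0}2^{-j}\frac{\E_{2^jR}}{2^jR},\qquad e_R\lesssim\frac{\E}R,\qquad e_R\le\frac{R'}Re_{R'}\quad\text{if }R\le R'.
\end{equation}
By the mean value property on a disk of radius $a_0/4$,
\begin{equation}\label{beta}
a_0|\beta|^2\lesssim e_{a_0}.
\end{equation}

For $F\in H^1(\Omega_t)$, the divergence theorem gives
\begin{equation}\label{green}
\int F|_{S_t}\,G\psi=\iint\nabla\varphi\cdot\nabla F,\qquad\int F|_{S_t}\,\psi_x=\iint(\varphi_xF_y-\varphi_yF_x).
\end{equation}
These remain valid if $\nabla F\in L^2$ and $F=O(\jb{z}^{-1})$. Likewise, the tensor $\nabla\varphi\otimes\nabla\varphi-\frac12|\nabla\varphi|^2I$ is divergence free and integrable. For any bounded Lipschitz field $X$ we therefore have the Rellich identity
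\begin{multline}\label{rellich}
\cT(X)\coloneqq\int\big(X_1\psi_xG\psi+(X\cdot N)\cN\big)\\
=\iint\Big(\tfrac12(\varphi_x^2-\varphi_y^2)(\partial_xX_1-\partial_yX_2)+\varphi_x\varphi_y(\partial_yX_1+\partial_xX_2)\Big).
\end{multline}
The left side depends only on $X|_{S_t}$, so the extension of $X$ into the fluid is at our disposal.

Fix a smooth function $0\le\chi\le1$ with $\chi(y)=1$ for $y\ge-1$ and $\chi(y)=0$ for $y\le-2$. Put $\ell(y)=\max(y,-\lambda)\chi(y)$, which equals $\eta$ on $S_t$. Then \eqref{rellich} shows that
\begin{equation}\label{layer}
\cT(0,w_R\ell)=\frac12\iint_Lw_R(\varphi_y^2-\varphi_x^2)+O(\lambda K_R).
\end{equation}

The next lemma takes the place of the trace theorem, whose constant would depend on the slope. Its proof is a Lipschitz truncation of rising sun type.

\begin{lemma}[Trace estimates]\label{trace}
\leavevmode
\begin{enumerate}[label=\rm(\alph*)]
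\item If $f=f(x)$ and $1\le D\le2R$, then
\[
\Big|\int f\psi_x\Big|+\Big|\int fG\psi\Big|\lesssim K_R^{1/2}\Big(\int\frac{D^{-1}f^2+Df_x^2}{w_R}\Big)^{1/2}.
\]
\item Let $\omega=1$ or $\omega=w_R$, and suppose that for $|\tau|\le1$,
\[
|F_\tau(x,\tau)|\le\gamma\omega(x),\qquad|F(x,\tau)|+|F_x(x,\tau)|\le\gamma\big(\omega(x)|\tau|+f(x)\big).
\]
Then
\[
\Big|\int F(x,\zeta)\psi_x\Big|+\Big|\int F(x,\zeta)G\psi\Big|\lesssim\gamma\Big(\iint_{y>-2}\omega|\nabla\varphi|^2+\int\omega(\zeta^2+H)+\int\frac{f^2}\omega\Big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), apply \eqref{green} to $f(x)\chi(y/D)$.

For (b), let $\uz(x)=\inf_{x'}(\zeta(x')+|x-x'|)$ be the largest $1$-Lipschitz function below $\zeta$, and let $O=\{\uz<\zeta\}$. The infimum is attained at a point outside $O$ within distance $2\lambda$ of $x$. Hence each component $(x_1,x_2)$ of $O$ has length at most $4\lambda$, and on it
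\[
\uz(x)=\min\big(\zeta(x_1)+x-x_1,\ \zeta(x_2)+x_2-x\big).
\]
Since $\zeta\ge\uz$ with equality at the endpoints, $\int_{x_1}^{x_2}|q|\ge x_2-x_1$. As $H\gtrsim|q|-\frac14$, it follows that $\int_{x_1}^{x_2}H\gtrsim x_2-x_1$, and so $\int_O\omega\lesssim\int\omega H$. Almost everywhere outside $O$ we have $|q|=|\uz_x|\le1$, and thus $q^2\lesssim H$.

Now set
\[
\tilde F(x,y)=\chi(y)\,F\big(x,\max(y-\eta^a(x),\uz(x))\big).
\]
This equals $F(x,\zeta)$ on $S_t$. In $\Omega_t$, the maximum lies between $\uz$ and $\zeta$, and it equals $\zeta$ when $x\notin O$. Therefore
\[
|\nabla\tilde F|\lesssim\gamma\big(\omega(|\zeta|+H^{1/2}+1_O)+f\big)1_{y>-2}.
\]
The claim follows from \eqref{green} and the Cauchy--Schwarz inequality.
\end{proof}

\section{Local energy decay}\label{decay}

This section is devoted to the following estimate.

\begin{proposition}\label{morawetz}
There exists $\lambda>0$, depending only on $g$ and $b$, such that \eqref{standing} implies
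\[
\sup_{R\ge1}\int_0^Te_R\,dt\lesssim\sup_{[0,T]}\E.
\]
\end{proposition}

We introduce two further parameters, $R_0\ge1$ and $h_0\in(0,1)$. Until the last step of the proof, implicit constants do not depend on $R_0$, $h_0$, or $\lambda$. Set
\[
\Lambda=\sup_{R\ge R_0}\int_0^Te_R\,dt,\qquad\varrho=R_0^{-1}+R_0h_0^{-1}\lambda^{1/2}.
\]
By \eqref{compare}, $\Lambda$ is finite and $\int_0^Te_{a_0}\,dt\le R_0\Lambda$. Fix $R\ge R_0$ and write $w=w_R$. The symbol $\err$ stands for any function of time with $\int_0^T|\err|\,dt\lesssim\varrho\Lambda$, uniformly in $R$. For example, $R^{-1}e_R$ and $h_0^{-1}\lambda^{1/2}(e_R+e_{a_0})$ are of this type.

\subsection{Weighted momentum}
Let $m=\arctan(x/R)$, so that $m_x=w$, and define
\[
J=\int m\zeta\psi_x,\qquad J_0=\int\zeta\psi_x.
\]

\begin{lemma}\label{J lemma}
We have $|J|\lesssim\E$, $|J_0'|\lesssim\mu e_{a_0}$, and
\begin{multline}\label{J identity}
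J'=\iint_Lw(\varphi_x^2-\varphi_y^2)+\frac\pi2\int_R^\infty(\varphi_x^2-\varphi_y^2)(0,-\lambda-s)\,ds\\
+\frac g2\int w\zeta^2+b\int w(2qH_q-H)+\err.
\end{multline}
\end{lemma}

\begin{proof}
The bound on $J$ is Lemma~\ref{trace}(b) with $\omega=1$ and $F=m\tau$. We insert \eqref{zeta} and \eqref{psi} into $J'=\int m\zeta_t\psi_x-\int(m\zeta)_x\psi_t$, and sort the result into four groups.

\emph{Kinetic terms.} These are $\int(m\psi_xG\psi-(m\zeta)_x\cN)=\cT(X)$, where $X|_{S_t}=(m,m\eta^a_x-w\zeta)$. We choose the extension
\[
X=(m,0)-(0,w\ell)+\big(0,(m\eta^a_x+w\eta^a)\chi\big).
\]
The last field contributes $O(\mu(e_{a_0}+e_R))$, and the second is given by \eqref{layer}. For the first, $\cT(m,0)=\frac12\iint w(\varphi_x^2-\varphi_y^2)$. The function $\varphi_x^2-\varphi_y^2=\re(\varphi_x-i\varphi_y)^2$ is bounded and harmonic in $\{y\le-\lambda\}$. By Poisson's formula,
\[
\int w(x)(\varphi_x^2-\varphi_y^2)(x,y)\,dx=\pi(\varphi_x^2-\varphi_y^2)(0,y-R),\qquad y\le-\lambda.
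\]
This accounts for the first two terms of \eqref{J identity}.

\emph{Potential terms.} Gravity gives $g\int(m\zeta)_x\zeta=\frac g2\int w\zeta^2$. By \eqref{chain}, surface tension gives
\[
-b\int(m\zeta)_x\partial_x[H_q]=b\int w(2qH_q-H)+b\int w_x\zeta H_q-b\int mH_p\eta^a_{xx}.
\]
By \eqref{H}, the last two integrals are $O(R^{-1}e_R)$ and $O(\mu e_{a_0})$.

\emph{Transport terms.} The terms containing $q\psi_x$ cancel, which leaves
\[
\int\big(w\zeta\Gamma_\tau-m\Gamma_x+mr\big)\psi_x.
\]
Apply Lemma~\ref{trace}(b) to $F=w\tau\Gamma_\tau$ with $\omega=w$, and to $F=m(r-\Gamma_x)$ with $\omega=\varpi$ and $f=|\beta|\varpi$. By \eqref{coefficients} and \eqref{beta}, the results are $O(\lambda e_R)$ and $O(\mu e_{a_0})$.

\emph{Source terms.} Let $\mathcal S(x,\tau)=\cR(x,\tau)+\Sigma(x,\eta^a+\tau)$ and $\tilde{\mathcal S}=\int_0^\tau\mathcal S\,d\tau'$. Then
\[
-\int(m\zeta)_x\mathcal S=\int w(\tilde{\mathcal S}-\zeta\mathcal S)+\int m\tilde{\mathcal S}_x.
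\]
We have $|\mathcal S|\lesssim\mu(|\tau|+|\beta|)$ and $|\mathcal S_x|\lesssim\mu\varpi(|\tau|+|\beta|)$. The two integrals are therefore $O(\mu(e_R+e_{a_0}))$ and $O(\mu e_{a_0})$.

This proves \eqref{J identity}. The same computation with $m=1$ and $w=0$ leaves only terms that are $O(\mu e_{a_0})$, which gives the bound on $J_0'$.
\end{proof}

Two terms in \eqref{J identity} have the wrong sign, namely $\varphi_y^2$ on the ray and $\varphi_y^2$ in the layer. We treat them in turn.

\subsection{Equipartition for long waves}
Let $\tilde w_s=x/(x^2+s^2)$. Then $\partial_x\tilde w_s=-\partial_sw_s$, and $|\partial_x^j\tilde w_s|\lesssim s^{-j}w_s$ for $j\ge1$. Define
\[
\theta(s)=\frac1\pi\int w_s\zeta,\qquad\nu(s)=-\frac1\pi\int\tilde w_s\psi_x,\qquad I=\int_R^\infty\theta(s)\nu(s)\,ds.
\]
In the linear theory, $\theta$ and $\nu$ are the vertical displacement and velocity at depth $s$ on the line $x=0$.

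\begin{lemma}\label{I lemma}
We have $|I|\lesssim\E$ and
\[
I'\ge(1-\lambda^{1/2})\int_R^\infty\varphi_y^2(0,-\lambda-s)\,ds-\frac g{2\pi}\int w\zeta^2+\err.
\]
\end{lemma}

\begin{proof}
Write $u(s)=\varphi_y(0,-\lambda-s)$. The Poisson and conjugate Poisson formulas give
\[
\pi u(s)=\int w_s\,\varphi_y(x,-\lambda)=-\int\tilde w_s\,\varphi_x(x,-\lambda).
\]
For $f=f(x)$, the divergence theorem in $L$ shows that
\[
\int fG\psi=\int f\varphi_y(x,-\lambda)+\iint_Lf_x\varphi_x,\qquad\int f\psi_x=\int f\varphi_x(x,-\lambda)-\iint_Lf_x\varphi_y.
\]
Moreover, $\iint_Lw_s|\nabla\varphi|\lesssim(\lambda K_s)^{1/2}$. Using \eqref{zeta}, \eqref{coefficients}, and \eqref{beta}, we conclude that
\begin{equation}\label{theta nu}
|\nu-u|+|\theta_t-u|\lesssim\lambda^{1/2}s^{-1}(e_s+e_{a_0})^{1/2}.
\end{equation}
Also $|\theta|\lesssim e_s^{1/2}\lesssim s^{-1/2}\E^{1/2}$, and $|u|\lesssim s^{-1}\E^{1/2}$ by the mean value property. This gives $|I|\lesssim\E$.

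Next we claim that
\begin{equation}\label{nu t}
|\nu_t-g\,\partial_s\theta|\lesssim s^{-2}e_s^{1/2}+\lambda s^{-3/2}(e_s+e_{a_0})^{1/2}.
\end{equation}
Set $f=\partial_x\tilde w_s$, so that $\pi\nu_t=\int f\psi_t$, and consider the terms of \eqref{psi}. Gravity gives exactly $\pi g\,\partial_s\theta$. Surface tension gives $-b\int f_xH_q=O(s^{-2}e_s^{1/2})$. Since $K_s\lesssim\lambda^2/s$,
\[
\Big|\int f\cN\Big|=|\cT(0,f\chi)|\lesssim s^{-1}K_s\lesssim\lambda s^{-3/2}e_s^{1/2}.
\]
In the transport term, $\Gamma_\tau=U_1|_{S_t}-(c+\beta_1)$. The constant part contributes $O(\lambda s^{-3/2}e_s^{1/2})$, by Lemma~\ref{trace}(a) with $D=R=s$. For the other part, let $D=\min(s,a_0)$ and apply \eqref{green} to $F=fU_1\chi(8y/D)$, whose support avoids the vortex. We have $|\nabla F|\lesssim\mu(sD)^{-1}w_s\,a_0\varpi$, and so
\[
\iint\frac{|\nabla F|^2}{w_s}\lesssim\frac{\mu^2}{s^2D}\int w_s(a_0\varpi)^2\lesssim\frac{\mu^2}{s^3}.
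\]
This part is thus also $O(\lambda s^{-3/2}e_s^{1/2})$. Finally, $\int|f\cR|\lesssim\mu^2s^{-2}e_{a_0}^{1/2}$. As $a_0\varpi\le a_0/|x|$, the bound \eqref{beta} gives
\[
\int|f\Sigma|\lesssim\mu|\beta|s^{-1}\int w_s\,(a_0/|x|)^{1/2}\lesssim\mu s^{-3/2}e_{a_0}^{1/2}.
\]
This proves \eqref{nu t}.

These bounds justify differentiating $I$ under the integral sign. Together they yield
\begin{multline*}
I'\ge(1-\lambda^{1/2})\int_R^\infty u^2\,ds-\frac g2\theta(R)^2\\
-C\int_R^\infty\big(s^{-2}e_s+\lambda^{1/2}s^{-3/2}(e_s+e_{a_0})\big)\,ds.
\end{multline*}
The last integral is of type $\err$, and $\pi\theta(R)^2\le\int w\zeta^2$ by the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Equipartition for short waves}
Fix a smooth, even, nonnegative function $\rho_1$ supported in $[-\frac12,\frac12]$ with integral $1$, and let $\rho=\rho_1*\rho_1$. For $h_0\le h\le R$, let $M$ denote convolution in $x$ with $h^{-1}\rho(\cdot/h)$. Then
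\[
(1-M)f=k*f_x,
\]
where $k$ is odd, supported in $[-h,h]$, and bounded by $1$. Because $h\le R$, convolution with a kernel supported in $[-h,h]$ is bounded on $L^1(w)$ and $L^2(w^{\pm1})$ by a multiple of the $L^1$ norm of the kernel. Define
\[
Q_h=\int w\zeta\,(1-M)\psi.
\]

\begin{lemma}\label{Q lemma}
We have $|Q_h|\lesssim\E$ and
\[
Q_h'\ge\frac12\iint_Lw(\varphi_x^2+3\varphi_y^2)+\frac12\iint_{-R<y<-\lambda}w|(1-M)\nabla\varphi|^2-\mathcal D_h-C\frac hRe_R+\err,
\]
where $|\mathcal D_h|\lesssim\Pi_R$. When $h=h_0$, moreover,
\begin{equation}\label{D small}
\mathcal D_{h_0}\le b\int wqH_q+Ch_0^{1/2}\Pi_R+\err.
\end{equation}
\end{lemma}

\begin{proof}
For any $f(x)$ we have $\int f(1-M)\psi=-\int(k*f)\psi_x$. Lemma~\ref{trace}(a) with $D=1+h$ therefore gives
\begin{equation}\label{oscillation}
\Big|\int f(1-M)\psi\Big|\lesssim R^{1/2}K_R^{1/2}\Big(\int\frac{f^2}w\Big)^{1/2}.
\end{equation}
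Taking $f=w\zeta$ shows that $|Q_h|\lesssim R^{1/2}e_R\lesssim\E$. With $Z=(1-M)(w\zeta)$, we have
\[
Q_h'=\int w\zeta_t(1-M)\psi+\int Z\psi_t.
\]

\emph{Kinetic terms.} The field $(0,w\ell-(w\eta^a+M(w\zeta))\chi)$ equals $(0,Z)$ on $S_t$. By \eqref{rellich} and \eqref{layer},
\begin{equation}\label{ZN}
\int Z\cN=\frac12\iint_Lw(\varphi_y^2-\varphi_x^2)+O(h_0^{-1}\lambda K_R).
\end{equation}
It remains to estimate $\int wG\psi\,(1-M)\psi$. Let $\psi^\flat=\varphi(\cdot,-\lambda)$. Integrating vertically across the layer gives $\|\psi-\psi^\flat\|_{L^2(w)}^2\lesssim\lambda K_R$. By Lemma~\ref{trace}(a) with $D=1$, replacing $M\psi$ by $M\psi^\flat$ thus costs $O(h_0^{-1}\lambda^{1/2}K_R)$. After this replacement, we apply \eqref{green} to
\[
F=\chi(y/R)\,w(x)\big(\varphi(x,y)-(M\varphi)(x,\min(y,-\lambda))\big).
\]

In the layer,
\[
\nabla\varphi\cdot\nabla F=w|\nabla\varphi|^2-w\varphi_xM\psi^\flat_x+w_x\varphi_x(\varphi-M\psi^\flat).
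\]
Apply the one-dimensional trace inequality on $-1-\lambda<y<-\lambda$ to $M\varphi_x$ and to $(1-M)\varphi$. Their $y$-derivatives are $\partial_xM\varphi_y$ and $(1-M)\varphi_y$, so we find that
\[
\|M\psi^\flat_x\|_{L^2(w)}\lesssim h_0^{-1}K_R^{1/2},\qquad\|(1-M)\psi^\flat\|_{L^2(w)}\lesssim RK_R^{1/2}.
\]
As the layer has thickness at most $2\lambda$, it contributes $\iint_Lw|\nabla\varphi|^2+O(h_0^{-1}\lambda^{1/2}K_R)$.

Below the layer, $\|(1-M)\varphi\|_{L^2(w)}\lesssim h\|\varphi_x\|_{L^2(w)}$ on each horizontal line. The terms where the derivative falls on $\chi(y/R)w$ are therefore $O(hK_R/R)$. For the main term, let $u=\nabla\varphi(\cdot,y)$ and note that
\begin{align*}
\int wu\cdot(1-M)u&=\frac1{2h}\int_\R\int_\R\rho\Big(\frac{x-x'}h\Big)w(x)|u(x)-u(x')|^2\,dx'\,dx+\frac12\int(w-Mw)|u|^2\\
&\ge\frac12\int w|(1-M)u|^2-C\frac hR\int w|u|^2
\end{align*}
by Jensen's inequality. Integrating against $\chi(y/R)$ and adding \eqref{ZN}, we obtain the two positive terms in the statement.

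\emph{Transport and source terms.} After an integration by parts, the terms containing $\Gamma$ or $r$ equal
\[
\int F(x,\zeta)\psi_x+\int\big(w_x\Gamma(x,\zeta)+wr\big)(1-M)\psi,
\]
where now
\[
F(x,\tau)=w\Gamma(x,\tau)-w\tau\Gamma_\tau(x,\tau)+M(w\zeta)\Gamma_\tau(x,\tau)-M\big(w\Gamma(\cdot,\zeta)\big).
\]
The two convolutions are regarded as given functions of $x$. Lemma~\ref{trace}(b) applies with $\omega=w$, $\gamma\approx\lambda/h_0$, and $f(x)=h^{-1}\int_{x-h}^{x+h}w|\zeta|$. It bounds the first integral by $Ch_0^{-1}\lambda e_R$. We have $\int(w_x\Gamma)^2/w\lesssim\lambda^2R^{-2}\Pi_R$ and $\int wr^2\lesssim\mu^2|\beta|^2/R$, so \eqref{oscillation} bounds the second by $C\lambda(e_R+e_{a_0})$. Also,
\[
\int|Z|(|\cR|+|\Sigma|)\lesssim\mu\int|Z|(|\zeta|+|\beta|)\lesssim\lambda(e_R+e_{a_0}).
\]
All of these are of type $\err$.

\emph{Potential terms.} What is left is $-\mathcal D_h$, where
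\[
\mathcal D_h=g\int w\zeta(1-M)\zeta+b\int(wq+w_x\zeta)(1-M)H_q.
\]
By \eqref{H}, $|q|\lesssim|H_q|+H$ and $|MH_q|\le2$. It follows that $|\mathcal D_h|\lesssim\Pi_R$.

Now let $h=h_0$. Write $(1-M)\zeta=k*q$, and split $q$ according to whether $|q|\le1$ or $|q|>1$. The first part of $k*q$ has $L^2(w)$ norm $O(h_0\Pi_R^{1/2})$. The second part is bounded and has $L^1(w)$ norm $O(h_0\Pi_R)$. Thus the gravitational term is $O(h_0^{1/2}\Pi_R)$. The term with $w_x$ is $O(R^{-1}\Pi_R)$. Next, $\|MH_q\|_{L^\infty}\lesssim h_0^{-1/2}\lambda$, and so \eqref{H} gives
\[
\int wq\,MH_q=\int wH_q\,MH_q+O(h_0^{-1}\lambda\Pi_R).
\]
Finally, $M=M_1^2$, where $M_1$ is the self-adjoint mollifier built from $\rho_1$. Hence
\[
\int wH_q\,MH_q=\int M_1(wH_q)\,M_1H_q\ge\int w(M_1H_q)^2-C\frac{h_0}R\Pi_R.
\]
This proves \eqref{D small}.
\end{proof}

\subsection{Proof of the decay estimate}
One more ingredient is needed to recover the slowly varying part of the velocity from its values on the ray.

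\begin{lemma}\label{compactness}
Let $n\ge1$, and let $M$ be the mollifier with $h=1/n$. There is a constant $C_n$ such that every holomorphic function $f$ on $\mathcal B=(-3,3)\times(-3,0)$ satisfies
\[
\iint_{(-1,1)\times(-1,0)}|Mf|^2\le\frac1n\iint_{\mathcal B}|f|^2+C_n\int_1^2|f(-is)|^2\,ds.
\]
\end{lemma}

\begin{proof}
Otherwise there is a sequence $f_j$, bounded in $L^2(\mathcal B)$, for which the left side is $1$ and the last integral tends to $0$. A subsequence converges weakly and locally uniformly. The limit is holomorphic and vanishes on a segment, so it is zero. Since $\partial_yMf_j=i\partial_xMf_j$, the sequence $Mf_j$ is bounded in $H^1((-1,1)\times(-1,0))$. It therefore tends to $0$ strongly in $L^2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{morawetz}]
Let $\bar\E=\sup_{[0,T]}\E$ and
\[
\mathcal A_R=\iint_Lw|\nabla\varphi|^2+\int_R^\infty|\nabla\varphi(0,-\lambda-s)|^2\,ds+\Pi_R.
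\]
Combining Lemmas~\ref{J lemma}, \ref{I lemma}, and \ref{Q lemma}, we find that
\begin{align*}
\Big(J+\frac{3\pi}4I+\frac34Q_{h_0}\Big)'&\ge\iint_Lw\Big(\frac{11}8\varphi_x^2+\frac18\varphi_y^2\Big)\\
&\quad+\int_R^\infty\Big(\frac\pi2\varphi_x^2+\frac\pi4(1-3\lambda^{1/2})\varphi_y^2\Big)(0,-\lambda-s)\,ds\\
&\quad+\frac g8\int w\zeta^2+b\int w\Big(\frac54qH_q-H\Big)-Ch_0^{1/2}e_R+\err.
\end{align*}
Every main term is now positive, because $qH_q\ge H$. Integrating in time gives
\begin{equation}\label{step one}
\int_0^T\mathcal A_R\,dt\lesssim\bar\E+(h_0^{1/2}+\varrho)\Lambda.
\end{equation}

Next, let $1\le n\le R_0$ and use Lemma~\ref{Q lemma} again, with $h=R/n$. This yields
\begin{equation}\label{step two}
\int_0^T\iint_{-R<y<-\lambda}w|(1-M)\nabla\varphi|^2\,dt\lesssim\bar\E+\int_0^T\Pi_R\,dt+(n^{-1}+\varrho)\Lambda.
\end{equation}
Lemma~\ref{compactness}, applied to $f(z)=(\varphi_x-i\varphi_y)(Rz-i\lambda)$, shows that
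\begin{equation}\label{step three}
\frac1R\iint_{|x|<R,\ -R<y<-\lambda}|M\nabla\varphi|^2\lesssim\frac{K_R}n+C_n\mathcal A_R.
\end{equation}
The three estimates \eqref{step one}--\eqref{step three} together control $R^{-1}\int_0^T\E_R\,dt$. Taking the supremum over $R\ge R_0$ and using \eqref{compare}, we arrive at
\[
\Lambda\le\frac Cn\Lambda+C_n'\big(\bar\E+(h_0^{1/2}+R_0^{-1}+R_0h_0^{-1}\lambda^{1/2})\Lambda\big),
\]
where $C$ does not depend on $n$. Choose first $n$ large, then $h_0$ small and $R_0\ge n$ large, and finally $\lambda$ small. As $\Lambda$ is finite, it follows that $\Lambda\lesssim\bar\E$. The range $1\le R\le R_0$ is covered by \eqref{compare}.
\end{proof}

\section{Asymptotic stability of solitary waves with a point vortex}\label{stability}

From here on, $\lambda$ is fixed as in Proposition~\ref{morawetz}. We show that the energy of the perturbation and the depth of the vortex can change only through local terms, which are now under control.

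\begin{lemma}\label{energy lemma}
If \eqref{standing} holds, then $|\E'|\lesssim\mu\sum_{j\ge0}2^{-j/2}e_{2^ja_0}$.
\end{lemma}

\begin{proof}
The derivative of $\frac12\iint|\nabla\varphi|^2$ is $\int(\psi_tG\psi-\cN\eta_t)$. Lemma~\ref{equations} therefore gives
\begin{multline*}
\E'=-\cT(V)+\int(\cR+\Sigma)G\psi\\
+\int\big(g\zeta-b\,\partial_x[H_q]\big)\big(r-\partial_x[\Gamma]\big)+b\dot a\int H_p\,\partial_a\eta^a_x.
\end{multline*}
Extend $V|_{S_t}$ as $\chi(8y/a_0)U-(c+\beta_1,0)$. The gradient of this field is $O(\mu\varpi)$ and is supported in $y>-a_0/4$, so $|\cT(V)|\lesssim\mu e_{a_0}$. Lemma~\ref{trace}(b) with $\omega=\varpi$ gives the same bound for $\int\cR G\psi$. By \eqref{coefficients}, \eqref{H}, and \eqref{beta}, it also holds for the last integral and for the terms containing $r$, after one integration by parts.

For the terms containing $\Gamma$, we have
\[
-\int\zeta\,\partial_x[\Gamma]=\int q\,\Gamma=-\int_\R\int_0^\zeta\Gamma_x(x,\tau)\,d\tau\,dx
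\]
and, by \eqref{chain},
\begin{multline*}
\int\partial_x[H_q]\,\partial_x[\Gamma]=-\int H_q(\Gamma_{xx}+q\Gamma_{x\tau})\\
-\int(\Gamma_{x\tau}+q\Gamma_{\tau\tau})(qH_q-H)+\int\Gamma_\tau H_p\eta^a_{xx}.
\end{multline*}
Each of these is $O(\mu e_{a_0})$ by \eqref{coefficients} and \eqref{H}.

Finally, multiply $\Sigma$ by a cutoff that vanishes for $|z+ia|\le a_0/8$ and equals $1$ for $|z+ia|\ge a_0/4$. Applying \eqref{green} and summing over dyadic annuli, we obtain
\[
\Big|\int\Sigma\,G\psi\Big|\lesssim\mu|\beta|\iint\varpi(z)|\nabla\varphi|\lesssim\mu|\beta|a_0^{1/2}\sum_{j\ge0}2^{-j/2}e_{2^ja_0}^{1/2}.
\]
The lemma now follows from \eqref{beta}.
\end{proof}

Let $P^a$ be the momentum \eqref{momentum} of the solitary wave with depth $a$.

\begin{lemma}\label{momentum lemma}
We have $\partial_aP^a=-\epsilon(1+O(\mu^2))$. If \eqref{standing} holds, then
\[
P=P^{a(t)}+J_0(t)+\mathcal L(t),\qquad|\mathcal L|\lesssim|\epsilon|\,e_{a_0}^{1/2}.
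\]
\end{lemma}

\begin{proof}
Differentiating $P^a+\epsilon a=\int\eta^a(U_1+\eta^a_xU_2)(x,\eta^a)$ with respect to $a$ gives $O(\mu^3)$, by Proposition~\ref{waves}. This proves the first claim. For the second, insert $\Phi=\Phi^a+\varphi$ in \eqref{momentum}. Green's theorem for the form $y\,d\Phi^a$ yields
\[
\mathcal L=\int\eta^a\psi_x+\int_\R\int_{\eta^a}^\eta U_1\,dy\,dx.
\]
The first term is $O(\mu^2a_0^{1/2}e_{a_0}^{1/2})$ by Lemma~\ref{trace}(a) with $D=R=a_0$. The second is bounded by $C\mu a_0\int\varpi|\zeta|\lesssim|\epsilon|e_{a_0}^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Choose $\mu_*$ and $\delta_*$ so small that \eqref{standing} holds whenever $\E\le4\delta_*^2$ and $a\in[a_0/2,2a_0]$. Let $[0,T_1]\subset[0,T)$ be any interval on which these two conditions hold, and let $\bar\E=\sup_{[0,T_1]}\E$. By Proposition~\ref{morawetz} and Lemma~\ref{energy lemma},
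\[
|\E(t)-\delta^2|\le C\mu\bar\E\le\tfrac14\bar\E\qquad\text{on }[0,T_1],
\]
after shrinking $\mu_*$. Hence $\frac12\delta^2\le\E(t)\le2\delta^2$ there. Lemma~\ref{J lemma} then gives
\begin{equation}\label{J0}
\int_0^{T_1}|J_0'|\,dt\lesssim\mu\delta^2=|\epsilon|\delta^2/a_0.
\end{equation}
Since $P$ is conserved and $e_{a_0}\lesssim\delta^2/a_0$, Lemma~\ref{momentum lemma} implies that
\[
|\epsilon|\,|a(t)-a_0|\lesssim|P^{a(t)}-P^{a_0}|\lesssim|\epsilon|\big(\delta^2a_0^{-1}+\delta a_0^{-1/2}\big).
\]
The factor $|\epsilon|$ cancels. For small $\delta_*$, both conditions are thus strictly improved, and by continuity they hold on all of $[0,T)$. This proves (a). Part (b) follows from Proposition~\ref{morawetz}, \eqref{compare}, \eqref{vortex}, and \eqref{beta}.

Now let $T=\infty$. By \eqref{J0}, $J_0(t)$ has a limit, and so $P^{a(t)}+\mathcal L(t)$ has a limit $P_\infty$. We know that $\mathcal L\in L^2(0,\infty)$, and that $t\mapsto P^{a(t)}$ is Lipschitz because $\beta$ is bounded. Averaging over $[t,t+\tau]$ shows that $\limsup_{t\to\infty}|P^{a(t)}-P_\infty|\lesssim|\epsilon|\tau$ for every $\tau>0$. As $a\mapsto P^a$ is strictly monotone, $a(t)$ converges to some $a_\infty$. Since $\beta\in L^2(0,\infty)$, \eqref{vortex} gives $\bar x(t)/t\to c(a_\infty)$.

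For $f\in C_c^\infty(\R)$, the function $t\mapsto\int f\zeta$ is square integrable by (b). Its derivative is bounded, by \eqref{zeta} and Lemma~\ref{trace}(a), so it tends to $0$. The family $\zeta(t)$ is bounded in $L^\infty\cap W^{1,1}_{\mathrm{loc}}$, and hence precompact in $L^2_{\mathrm{loc}}$. Therefore $\zeta(t)\to0$ in $L^2_{\mathrm{loc}}$, while $\eta^{a(t)}\to\eta^{a_\infty}$ uniformly. The last statement in (c) is immediate from (b).

Under the hypothesis of (d), the standard estimates for the Dirichlet--Neumann operator \cite[Chapter 3 and Appendix A]{Lannes} show that $\nabla\varphi|_{S_t}$ is bounded in $H^{\sigma-1}$. By Lemma~\ref{equations}, $\eta_t$, $\zeta_t$, and $\varphi_t|_{S_t}$ are then bounded in $H^1(\R)$, and so $\nabla\varphi_t$ is bounded in $L^2(\Omega_t)$. Thus $e_R$ has a bounded derivative. Being integrable, it tends to $0$. By \eqref{beta}, so does $\beta$.
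\end{proof}

\begin{proof}[Proof of Corollary~\ref{rigidity}]
If $\delta>0$, then localization and Theorem~\ref{main}(a) provide an $R$ such that $\E_R(t)\ge\delta^2/4$ for all $t$. This contradicts (b). So $\delta=0$, and (a) shows that $\E$ vanishes identically and $a\equiv a_0$. A time-periodic solution is localized by Dini's theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{irrotational}]
In the frame of the observer, \eqref{zeta} and \eqref{psi} hold with $\Gamma=-\dot{\bar x}\tau$ and $r=\cR=\Sigma=0$. If $|\dot{\bar x}|\le\lambda$, then \eqref{coefficients} holds with $\mu=0$. The proof of Proposition~\ref{morawetz} applies unchanged, with the terms containing $e_{a_0}$ absent. Since $\E$ is conserved, the theorem follows.
\end{proof}

\appendix

\section{Existence theory}\label{existence}

The waves in \cite{SWZ,VWW} are constructed in Sobolev spaces. We need them to extend analytically above the surface, with decay, and uniformly for large depth. We therefore construct them again using conformal variables, as is done for gravity waves in \cite{CVWW}.

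\begin{proof}[Proof of Proposition~\ref{waves}]
We look for the fluid domain as the image of the lower half-plane under
\begin{equation}\label{cauchy}
Z(\alpha)=\alpha+Y(\alpha),\qquad Y(\alpha)=\frac1\pi\int_\R\frac{\sy(s)}{\alpha-s}\,ds,
\end{equation}
where $\sy$ is real and even. On the real axis, $\im Z=\sy$ and $\re Z'=1+|\partial_\alpha|\sy$. Place the vortex at $Z(-iA)$, where $a_0/3<A<3a_0$, and take the complex potential in the moving frame to be
\[
W(\alpha)=-c\alpha+\frac\epsilon{2\pi i}\log\frac{\alpha+iA}{\alpha-iA},\qquad W'(\alpha)=-c-\frac{\epsilon A}{\pi(\alpha^2+A^2)}.
\]
The kinematic condition holds because $W'$ is real on the real axis. Expanding the relative velocity $W'/Z'$ at $\alpha=-iA$, we see that the vortex is at rest exactly when
\begin{equation}\label{speed}
c=-\frac\epsilon{4\pi A}\Big(1-iA\frac{Z''(-iA)}{Z'(-iA)}\Big).
\end{equation}
This number is real since $\sy$ is even. With $c$ so defined, it remains to solve Bernoulli's equation
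\begin{equation}\label{bernoulli}
g\sy-b\sy''=b(\kappa-\sy'')+\frac{c^2}2-\frac{(W')^2}{2|Z'|^2},
\end{equation}
where
\[
|Z'|^2=(1+|\partial_\alpha|\sy)^2+(\sy')^2,\qquad\kappa=\frac{(1+|\partial_\alpha|\sy)\sy''-\sy'\,|\partial_\alpha|\sy'}{|Z'|^3}.
\]

Let $\mathbb A^j$ be the space of functions that are holomorphic in $|\im\alpha|<a_0/4$ and real on $\R$, with finite norm
\[
\sup_{|t|<a_0/4}\ \sup_{x\in\R}\ (a_0\varpi(x))^{-1}\|\sy(\cdot+it)\|_{C^{j,1/2}([x-1,x+1])}.
\]
These are Banach algebras, uniformly in $a_0$. The operators $(g-b\partial_\alpha^2)^{-1}\colon\mathbb A^0\to\mathbb A^2$ and $|\partial_\alpha|\colon\mathbb A^2\to\mathbb A^1$ act by convolution along horizontal lines, and are also bounded uniformly in $a_0$. Indeed, the parts of their kernels near the origin obey the usual H\"older estimates. The remaining parts are $O(\jb x^{-2})$ together with their derivatives, and $\jb{\cdot}^{-2}*\varpi\lesssim\varpi$. Moreover, \eqref{cauchy} gives $|Y'(-iA)|+A|Y''(-iA)|\lesssim\|\sy\|_{L^\infty}/A$.

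The right side of \eqref{bernoulli} is therefore a smooth function of $(\sy,A)$ with values in $\mathbb A^0$, for even $\sy$ in a small ball of $\mathbb A^2$. It is $O(\mu^2)$ at $\sy=0$. Its derivative with respect to $\sy$ is $O(\|\sy\|_{\mathbb A^2}+\mu^2)$, and its derivative with respect to $A$ is $O(\mu^2/a_0)$. The contraction principle provides a solution with
\[
\|\sy\|_{\mathbb A^2}+a_0\|\partial_A\sy\|_{\mathbb A^2}\lesssim\mu^2.
\]

Now move the contour in \eqref{cauchy} to $\im s=a_0/5$. This extends $Y$ to $\im\alpha<a_0/8$, where
\[
|Y^{(j+1)}|+a_0|\partial_AY^{(j+1)}|\lesssim_j\mu^2a_0^{-j}\varpi(\alpha),\qquad|Y|+a_0|\partial_AY|\lesssim\mu^2(a_0\varpi(\alpha))^{1/2}.
\]
The first bound follows from the semigroup property of the Poisson kernel, and the second by integrating from $\alpha-i\infty$. In particular, $Z$ is univalent on this half-plane, its image contains $\{y<a_0/16\}$, and $Z(\R)$ is a graph. The depth $a=A-\im Y(-iA)$ satisfies $a=A+O(\mu^2)$ and $da/dA=1+O(\mu^2)$, so it can be used as the parameter on $[a_0/2,2a_0]$. The surface and the potential are given by
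\[
\eta^a(\re Z(\alpha))=\sy(\alpha)\quad(\alpha\in\R),\qquad\Phi^a(Z(\alpha))=\re\Big(cY(\alpha)+\frac\epsilon{2\pi i}\log\frac{\alpha+iA}{\alpha-iA}\Big).
\]
The stated estimates follow by differentiating these formulas and \eqref{speed}.

For fixed $a_0$, these waves are symmetric and tend to zero with $\epsilon$ in the spaces of \cite[Appendix B]{VWW}. By the uniqueness in the implicit function theorem used there, the two families coincide when $\epsilon$ is small.
\end{proof}

\end{document}
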